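\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[only,llbracket,rrbracket]{stmaryrd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jump}[1]{\llbracket#1\rrbracket}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ab}{{\alpha\beta}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
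\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{Regularity and optimal convergence rates of discontinuous Galerkin and $C^0$-interior penalty methods for planar Hamilton--Jacobi--Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rate at which discontinuous Galerkin and $C^0$-interior penalty methods can approximate uniformly elliptic Hamilton--Jacobi--Bellman equations on convex polygons, under assumptions on the data alone. The main result is a regularity theorem: for $C^{1,1}$ data and any compact control set, the solution belongs locally to $W^{s,1}$ for every $s<4$. This is almost one derivative more than the classical theory provides, and it is false for $s=4$. We deduce that an adaptive algorithm with cubic elements converges in the discrete $H^2$-norm like $N^{-s}$ for every $s<1$, where $N$ is the total number of elements in all meshes used. The exponent $1$ cannot be exceeded for any polynomial degree. The gain comes from the convexity of the equation: for Isaacs equations the sharp exponent is $1/2$, which quadratic elements already attain. The regularity theorem is proved by induction on the dimension of the set of optimal diffusion matrices.
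\end{abstract}

\section{Introduction}

We study the accuracy of finite element approximations of the Hamilton--Jacobi--Bellman (HJB) equation
\begin{equation}\label{eq:hjb}
\begin{aligned}
\sup_{\alpha\in\sA}\left[L^\alpha u-f^\alpha\right]&=0&&\text{in }\Om,\\
u&=0&&\text{on }\p\Om,
\end{aligned}
\end{equation}
on a bounded convex polygon $\Om\subset\R^2$, for uniformly elliptic operators $L^\alpha$ in nondivergence form. The solution is the value function of a stochastic control problem~\cite{FS}. When the diffusion is controlled, the optimal feedback depends on $\nabla^2u$, so it matters how well the Hessian is approximated.

Monotone schemes converge for very general problems~\cite{BS}, but their order of consistency is at most two, which corresponds to $N^{-1}$ for $N$ nodes in the plane, and they may need wide stencils~\cite{MW}. See~\cite{Kr2} for error bounds in the uniformly elliptic case. The wish for higher order on general meshes led Smears and S\"uli~\cite{SS13,SS14} to discontinuous Galerkin (DG) methods that are stable in $H^2$-type norms under the Cordes condition. In two dimensions, and without lower-order terms, this condition is simply uniform ellipticity. Their approach now includes $C^0$-interior penalty (IP), mixed and virtual element methods~\cite{NW,BK,GS,BCDN}. Kawecki and Smears proved that a large family of DG and $C^0$-IP methods is quasi-optimal for HJB and Isaacs equations~\cite{KS}, and that adaptive versions converge~\cite{KS2}.

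These results reduce the error analysis to a question about the exact solution, namely how well it can be approximated. The rates in the works above assume that $u$ is sufficiently smooth, and high order is usually tested on manufactured solutions. Yet smooth data do not give smooth solutions, since third derivatives can jump wherever the optimal control switches, and little is known about where this happens. The classical theory gives $u\in C^{2,\gamma}_{\mathrm{loc}}$~\cite{Ni,Ev,Kr1}, and difference quotients give $u\in H^3_{\mathrm{loc}}$, as in the work of Brezis and Evans~\cite{BE} on two operators. For two operators with constant coefficients in the plane, Caffarelli, De Silva and Savin~\cite{CDS} obtained $C^{2,1}$ estimates, but Fern\'andez-Real~\cite{FR} recently showed that these fail for three operators. The optimal regularity for Bellman equations is listed as an open problem in~\cite[Section~4.5]{FRRO}. None of these results gives more than three derivatives, and three derivatives only justify quadratic elements, with an $H^2$-error of order $N^{-1/2}$. To our knowledge, no higher degree has been proved to do better for general HJB equations.

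Here we settle this question in the plane. Our main result, Theorem~\ref{thm:main}, implies that for $C^{1,1}$ data
\[
u\in W^{s,1}_{\mathrm{loc}}(\Om)\qquad\text{for all }s<4.
\]
The control set is arbitrary, the constants do not depend on the number of controls, and there is no restriction on the ellipticity ratio or on the switching set. It is well known that smoothness measured with low integrability governs adaptive approximation~\cite{DD,BDDP,GM}. We use this to show in Theorem~\ref{thm:rate} that the methods of~\cite{KS}, with degree $p\geq3$ and a simple adaptive algorithm, satisfy
\[
\norm{u-u_{\cT}}_{\cT}\leq C_sN^{-s}\qquad\text{for all }s<1,
\]
in the discrete $H^2$-norm. Thus cubic elements attain, up to an arbitrarily small loss, the rate that they have for smooth solutions. Theorem~\ref{thm:sharp} shows that no degree does better on this class of problems, and that for Isaacs equations no degree improves on $N^{-1/2}$.

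The proof of Theorem~\ref{thm:main} starts from the following observation. At each point, the optimal control provides a constant matrix $a$ such that $a:\nabla^2u$ is, up to a small error, touched from above by an affine function. We follow the convex hull of these matrices through a hierarchy of dyadic squares. The hull can shrink appreciably only a bounded number of times. When it is nearly flat, we use induction on its dimension, in the spirit of quantitative stratification~\cite{CN}. Otherwise, an argument with concave envelopes shows that, apart from a summable error, the equation depends on $x$ only through a linear shift of the Hessian. In suitable coordinates, the switching functions are then derivatives of solutions of linear planar equations, and we can count the squares in which they vanish.

We do not treat three dimensions or the endpoint rate $N^{-1}$. Our algorithm rebuilds the mesh at each step and assumes exact discrete solutions; we make no claim about D\"orfler marking.

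Section~\ref{sec:reg} contains the assumptions and the regularity results, and Section~\ref{sec:notation} describes the meshes and the numerical methods. The convergence rates and their sharpness are the subject of Section~\ref{sec:rates}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Regularity of the solution}\label{sec:reg}

For comparison with~\eqref{eq:hjb}, we also consider the Isaacs equation
\begin{equation}\label{eq:isaacs}
\inf_{\beta\in\sB}\sup_{\alpha\in\sA}\left[L^\ab u-f^\ab\right]=0\ \text{ in }\Om,\qquad u=0\ \text{ on }\p\Om,
\end{equation}
where $L^\ab v\coloneqq a^\ab:\nabla^2v+b^\ab\cdot\nabla v-c^\ab v$. Equation~\eqref{eq:hjb} is the case where $\sB$ is a single point. The sets $\sA$ and $\sB$ are compact metric spaces, and $a,b,c,f$ are continuous on $\overline\Om\times\sA\times\sB$. The matrices $a^\ab$ are symmetric with $\underline\nu I\leq a^\ab\leq\overline\nu I$ for some $\underline\nu>0$, and $c^\ab\geq0$. If $b$ or $c$ is not identically zero, we assume that for some $\lambda>0$ and $\nu\in(0,1]$,
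\begin{equation}\label{eq:cordes}
\frac{\abs{a^\ab}^2+\abs{b^\ab}^2/2\lambda+(c^\ab/\lambda)^2}{(\Tr a^\ab+c^\ab/\lambda)^2}\leq\frac1{2+\nu}.
\end{equation}
Matrices and tensors carry the Frobenius norm. By~\cite[Theorem~2.3]{KS} and its proof, \eqref{eq:isaacs} has a unique strong solution $u\in H^2(\Om)\cap H^1_0(\Om)$, whose norm is bounded in terms of the data. Condition~\eqref{eq:cordes} is needed only for this fact and for the stability of the numerical methods. For $k\in\{1,2\}$, we introduce the assumption
\begin{equation}\tag{D$k$}
a^\ab,\ b^\ab,\ c^\ab,\ f^\ab\ \text{ are bounded in }W^{k,\infty}(\Om)\text{ uniformly in }\alpha\text{ and }\beta.
\end{equation}

We write $X\lesssim Y$ if $X\leq CY$, where $C$ may depend on $\Om$, $\underline\nu$, $\overline\nu$, $\lambda$, $\nu$, the bounds in (D$k$), the exponents in the statement at hand, and later on the initial mesh and the numerical method. The norm of $L^2(\omega)$ is $\norm{\cdot}_\omega$. The open disc with centre $x$ and radius $t$ is $B_t(x)$, with $B_t\coloneqq B_t(0)$, and $\theta B$ is the concentric dilate of a disc $B$. Let $r(x)$ be the distance from $x$ to the corners of $\Om$, and let $\bP_p$ be the space of polynomials of degree at most $p$.

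With $m\coloneqq\underline\nu/(2\overline\nu)$, define
\[
\cS\coloneqq\{a\in\R^{2\times2}_{\mathrm{sym}}:\ \Tr a=1,\ a\geq mI\}.
\]
This compact convex set contains $a^\ab/\Tr a^\ab$ and lies in the two-dimensional affine plane of symmetric matrices of trace one. For $a\in\cS$ we have $\frac12\leq\abs a^2\leq m^2+(1-m)^2<1$ and $\abs{I-a/\abs a^2}^2=2-\abs a^{-2}$. Hence there is $\kappa<1$ such that
\begin{equation}\label{eq:kappa}
\abs{\Tr M}\leq\kappa\abs M+2\abs{a:M}\qquad\forall a\in\cS,\ \forall M\in\R^{2\times2}_{\mathrm{sym}}.
\end{equation}

\subsection{Third derivatives}

The estimates of this subsection do not use convexity of the equation, and follow from the classical difference quotient and hole-filling~\cite{Wi} techniques. We shall often use Morrey's theorem~\cite[Theorem~7.19]{GT} in the following form. Let $\gamma\in(0,1)$ and let $B$ have radius $t$. If $\norm{\nabla w}_{B_\rho(y)}\leq(\rho/t)^\gamma$ for all $y\in B$ and $\rho\leq t$, then $\abs{w(x)-w(y)}\lesssim(\abs{x-y}/t)^\gamma$ in $B$.

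\begin{lemma}\label{lem:local}
Let $D$ be a bounded convex open set and $B=B_t(x_0)$. Suppose that $z\in H^2(D\cap2B)$ vanishes on $\p D\cap2B$ and satisfies $\abs{\Delta z}\leq\kappa\abs{\nabla^2z}+\phi$. Then, with $A\coloneqq D\cap(2B\setminus B)$,
\begin{equation}\label{eq:cacc}
\norm{\nabla^2z}_{D\cap B}\lesssim t^{-1}\norm{\nabla z}_A+t^{-2}\norm z_A+\norm\phi_{D\cap2B}.
\end{equation}
There is also $\gamma_0\in(0,\frac12)$ with the following property. Let the hypotheses on $z$ hold with $B$ in place of $2B$. Suppose that $B\subset D$, or that $D=\Om$, $x_0$ is a corner and $\Om\cap B$ is a circular sector. Then
\begin{equation}\label{eq:decay}
\norm{\nabla^2z}_{D\cap B_\rho(x_0)}\lesssim(\rho/t)^{\gamma_0}\left(\norm{\nabla^2z}_{D\cap B}+t^{1/2}\norm\phi_{L^4(D\cap B)}\right)\qquad\forall\rho\leq t.
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi$ be a cut-off function supported in $2B$ and equal to one on $B$. The Miranda--Talenti inequality~\cite{MPS} on the convex set $D\cap2B$ gives $\norm{\nabla^2(\chi z)}\leq\norm{\Delta(\chi z)}$. Expanding both sides and absorbing $\kappa\norm{\chi\nabla^2z}$ gives~\eqref{eq:cacc}.

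Next apply~\eqref{eq:cacc} with radius $\rho\leq t/2$. In the interior case we may subtract an affine function from $z$. At a corner, $z$ and its tangential derivative vanish on each of the two sides, whose directions are linearly independent. In both cases Poincar\'e's inequality bounds the first two terms on the right by $C\norm{\nabla^2z}_A$. Thus $J(\rho)\coloneqq\norm{\nabla^2z}^2_{D\cap B_\rho(x_0)}$ satisfies $J(\rho)\leq C(J(2\rho)-J(\rho))+C\rho\norm\phi^2_{L^4(D\cap B)}$. Adding $CJ(\rho)$ to both sides and iterating proves~\eqref{eq:decay}.
\end{proof}

Set $\gamma\coloneqq\gamma_0/2$ and
\[
\Theta_0\coloneqq1+\abs u+\abs{\nabla u}+\abs{\nabla^2u},\qquad\Theta\coloneqq\Theta_0+\abs{\nabla^3u},\qquad\Psi\coloneqq r^{1-\gamma}\Theta+r^{-\gamma}\abs{\nabla^2u}.
\]

\begin{theorem}[Weighted $H^3$-regularity]\label{thm:H3}
Under \textup{(D1)}, the solution of~\eqref{eq:isaacs} belongs to $H^3_{\mathrm{loc}}(\Om)\cap C^2(\Om)$ and $\norm\Psi_\Om\lesssim1$. For every disc $B$ of radius $t$ with $2B\subset\Om$,
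\begin{equation}\label{eq:osc}
\osc_B\nabla^2u+t\sup_B\Theta_0\lesssim\norm\Theta_{2B}.
\end{equation}
\end{theorem}
\begin{proof}
For fixed $x$, let $G(M)$ be the left-hand side of~\eqref{eq:isaacs} at $x$ with $\nabla^2u(x)$ replaced by $M$. The difference $G(M)-G(M')$ lies between the extreme values of $a^\ab(x):(M-M')$. It therefore equals $\theta\,a:(M-M')$ for some $a\in\cS$ and $\theta\geq2\underline\nu$. Let $z\coloneqq(u(\cdot+\xi)-u)/\abs\xi$. The equations at $x$ and $x+\xi$, together with (D1) and~\eqref{eq:kappa}, give
\[
\abs{\Delta z}\leq\kappa\abs{\nabla^2z}+C\left(\Theta_0(\cdot+\xi)+\abs z+\abs{\nabla z}\right).
\]
Applying~\eqref{eq:cacc} in interior discs and letting $\xi\to0$, we find that $u\in H^3_{\mathrm{loc}}(\Om)$ and that, for each unit vector $e$,
\begin{equation}\label{eq:ue}
\abs{\Delta\p_eu}\leq\kappa\abs{\nabla^2\p_eu}+C\Theta_0\qquad\text{a.e.\ in }\Om.
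\end{equation}
Near a side with unit tangent $e$ and normal $n$, we can use~\eqref{eq:cacc} for $\xi$ parallel to $e$. Moreover, \eqref{eq:ue} for the direction $n$ gives $(1-\kappa)\abs{\p_n^3u}\lesssim\abs{\nabla^2\p_eu}+\Theta_0$. Hence, if $B$ has radius $t$ and $3B$ meets at most one side,
\begin{equation}\label{eq:H3loc}
\norm{\nabla^3u}_{\Om\cap B}\lesssim t^{-1}\norm{\nabla^2u}_{\Om\cap3B}+t^{-2}\norm{\nabla u}_{\Om\cap3B}+\norm{\Theta_0}_{\Om\cap3B}.
\end{equation}

Comparing $G(\nabla^2u)=0$ with $G(0)$ shows that $\abs{\Delta u}\leq\kappa\abs{\nabla^2u}+C(1+\abs u+\abs{\nabla u})$. Since $H^2(\Om)\subset W^{1,4}(\Om)$, \eqref{eq:decay} at the corners gives $\norm{\nabla^2u}_{\{r<R\}}\lesssim R^{\gamma_0}$. Poincar\'e's inequality then gives $\norm{\nabla u}_{\{r<R\}}\lesssim R^{1+\gamma_0}$. Covering $\{R<r<2R\}$ by boundedly many discs and using~\eqref{eq:H3loc}, we get $\norm\Theta_{\{R<r<2R\}}\lesssim R^{\gamma_0-1}$. Summation over dyadic $R$ yields $\norm\Psi_\Om\lesssim1$.

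Finally, let $2B\subset\Om$. The Sobolev inequality gives $t^{1/2}\norm{\Theta_0}_{L^4(2B)}\lesssim\norm\Theta_{2B}$. By~\eqref{eq:ue}, \eqref{eq:decay} and Morrey's theorem, $\nabla^2u$ is continuous and $\osc_B\nabla^2u\lesssim\norm\Theta_{2B}$. Comparing $\nabla^2u$, $\nabla u$ and $u$ in turn with their means over $B$ completes~\eqref{eq:osc}.
\end{proof}

\subsection{Almost four derivatives for HJB equations}

We use the convexity of~\eqref{eq:hjb} through a single property. Given a disc $B$, a set $\cZ\subset\cS$ and $\sigma\geq0$, let $\cK(B,\cZ,\sigma)$ consist of the functions $v\in C^2(B)$ with bounded Hessian such that, for every $x\in B$, there are $a\in\cZ$ and $g\in\R^2$ with
\begin{equation}\label{eq:class}
a:\left(\nabla^2v(y)-\nabla^2v(x)\right)\leq g\cdot(y-x)+\sigma\abs{y-x}\qquad\forall y\in B.
\end{equation}
Adding a cubic polynomial to $v$ preserves this class. The rescaling $v\mapsto\theta t^{-2}v(x_0+t\,\cdot)$, with $\theta,t>0$, replaces $\sigma$ by $\theta t\sigma$.

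\begin{lemma}\label{lem:inclass}
Let $u$ solve~\eqref{eq:hjb} and assume \textup{(D2)}. If $2B\subset\Om$, then $u\in\cK(B,\cS,\sigma)$ with $\sigma\lesssim\norm\Theta_{2B}$.
\end{lemma}
\begin{proof}
Write $H\coloneqq\nabla^2u$. Fix $x\in B$, let $\alpha$ attain the supremum in~\eqref{eq:hjb} at $x$, and set $\psi\coloneqq a^\alpha:H(x)+b^\alpha\cdot\nabla u-c^\alpha u-f^\alpha$. Then $\psi(x)=0$, and for $y\in B$,
\[
0\geq(L^\alpha u-f^\alpha)(y)=a^\alpha(x):(H(y)-H(x))+(a^\alpha(y)-a^\alpha(x)):(H(y)-H(x))+\psi(y).
\]
By (D2) and~\eqref{eq:osc}, $\osc_BH+\osc_B\nabla\psi\lesssim\norm\Theta_{2B}$. So the last two terms together differ from $\nabla\psi(x)\cdot(y-x)$ by at most $C\norm\Theta_{2B}\abs{y-x}$. It remains to divide by $\Tr a^\alpha(x)$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $v\in\cK(B_1,\cS,\sigma)$ and $R<1$. For $x\in B_R$, any vector $g$ in~\eqref{eq:class} satisfies $\abs g\leq C_R(\norm{\nabla^2v}_{L^\infty(B_1)}+\sigma)$. Furthermore,
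\begin{equation}\label{eq:compact}
\norm{\nabla^2v}_{C^{\gamma_0}(B_R)}+\norm{\nabla^3v}_{B_R}\leq C_R\left(\norm{\nabla^2v}_{B_1}+\sigma\right).
\end{equation}
\end{lemma}
\begin{proof}
Write $H\coloneqq\nabla^2v$ and $X\coloneqq\norm H_{L^\infty(B_1)}+\sigma$. Taking $y=x-(1-R)g/\abs g$ in~\eqref{eq:class} bounds $g$. For $x,y\in B_R$, the matrices $a_x$ and $a_y$ from~\eqref{eq:class} therefore satisfy
\[
a_x:(H(y)-H(x))\leq C_RX\abs{y-x},\qquad a_y:(H(y)-H(x))\geq-C_RX\abs{y-x}.
\]
Some convex combination of them satisfies both inequalities. By~\eqref{eq:kappa}, the difference quotients $z$ of $v$ obey $\abs{\Delta z}\leq\kappa\abs{\nabla^2z}+2C_RX$ locally in $B_R$. Since $R$ is arbitrary, Lemma~\ref{lem:local} and Morrey's theorem give~\eqref{eq:compact} with $C_RX$ on the right.

To pass to the $L^2$-norm, let $Y\coloneqq\sup_x(1-\abs x)\abs{H(x)}$, and choose $x_0$ with $d\abs{H(x_0)}\geq Y/2$, where $d\coloneqq1-\abs{x_0}$. Then $\abs H\leq2Y/d$ on $B_{d/2}(x_0)$. The estimate just proved, rescaled to this disc, gives $\abs{H-H(x_0)}\lesssim\theta^{\gamma_0}(Y/d+\sigma)$ on $B_{\theta d}(x_0)$ for $\theta\leq\frac14$. Averaging over this disc yields $Y\lesssim\theta^{\gamma_0}(Y+\sigma)+\theta^{-1}\norm H_{B_1}$. For small $\theta$ we obtain $Y\lesssim\norm H_{B_1}+\sigma$. Applying the first part of the proof in $B_{(1+R)/2}$ now gives~\eqref{eq:compact}.
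\end{proof}

For a closed axis-parallel square $Q$ of side $h_Q$, let $B_Q$ be the concentric disc of radius $h_Q$. Let $\cD_k(Q)$ be the partition of $Q$ into $4^k$ equal squares. If $Q'\in\cD_k(Q)$ and $\theta\geq1$, then $\theta B_{Q'}\subset\theta B_Q$. We measure the distance of $v$ from cubic polynomials by
\[
E(v,B)\coloneqq\min_{P\in\bP_3}\norm{\nabla^2(v-P)}_{L^\infty(B)}.
\]

\begin{theorem}[Regularity for HJB equations]\label{thm:main}
Let $u$ solve~\eqref{eq:hjb}, assume \textup{(D2)}, and let $\eps>0$. For every square $W$ with $4B_W\subset\Om$,
\begin{equation}\label{eq:main}
\sum_{Q\in\cD_k(W)}E(u,2B_Q)\lesssim2^{\eps k}\norm\Theta_{4B_W}\qquad\forall k\geq0.
\end{equation}
In particular, $u\in W^{s,1}_{\mathrm{loc}}(\Om)$ for all $s<4$.
\end{theorem}

We prove~\eqref{eq:main} in Section~\ref{sec:proof}. The last assertion follows from it. Indeed, for $x\in Q$ and $\abs\xi\leq h_Q$, the centred second difference of $\nabla^2u$ at $x$ with step $\xi$ is at most $4E(u,2B_Q)$. Its $L^1(W)$-norm is therefore $O(\abs\xi^{2-\eps})$, so that $\nabla^2u\in B^{2-\eps}_{1,\infty}$ locally.

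\begin{remark}[Sharpness]
For a smooth function, each of the $4^k$ terms in~\eqref{eq:main} is $O(4^{-k})$. Thus, on average and up to the factor $2^{\eps k}$, the solution is as close to cubics as a smooth function. The endpoint $s=4$ fails. If $\Om$ meets the line $x_1=0$, the solution of $\sup_{\alpha=\pm1}[\Delta u+\alpha x_1]=0$ differs from $-\abs{x_1}^3/6$ by a harmonic function, and so is not in $W^{4,1}_{\mathrm{loc}}(\Om)$.
\end{remark}

\section{Setting and notation}\label{sec:notation}

\paragraph{Meshes.}
Fix a conforming triangulation $\cT_0$ of $\Om$ with the usual matching labelling for newest vertex bisection. A \emph{mesh} is a conforming refinement of $\cT_0$ by this rule; all meshes are uniformly shape-regular. Let $\bF$ be the set of all closed triangles obtainable from $\cT_0$ by bisection. For $K\in\bF$, set $h_K\coloneqq\abs K^{1/2}$ and $r_K\coloneqq\min_Kr$. If $K$ has generation $i$, that is, results from $i$ bisections, then $h_K$ is comparable to $2^{-i/2}$. We use the closure estimate of~\cite{BDD,St}: if $\cT$ is produced from $\cT_0$ by repeatedly bisecting marked elements and restoring conformity, then $\#\cT-\#\cT_0$ is at most a constant times the total number of marked elements. A \emph{uniform refinement} bisects every element twice, which halves all edges and preserves conformity.

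\paragraph{Neighbourhoods.}
By shape-regularity, there is $c_0>0$ with the following properties for every element $K$ of every mesh. Each point of $\Om$ within distance $2c_0h_K$ of $K$ lies in an element that meets $K$. Also, $\dist(K,\p\Om)\geq2c_0h_K$ unless $K$ meets $\p\Om$. For $K\in\bF$, define
\[
U_K\coloneqq\{x\in\Om:\dist(x,K)<c_0h_K\},\qquad e(v,K)\coloneqq\min_{P\in\bP_3}\norm{\nabla^2v-\nabla^2P}_{U_K},
\]
where the Hessian of a finite element function is taken piecewise. The sets $U_K$ are convex. They have bounded overlap when $K$ ranges over one mesh, or over one generation of $\bF$.

\paragraph{Numerical methods.}
Fix $p\geq2$. Let $V_\cT$ be either the space of all piecewise polynomials of degree at most $p$ on $\cT$ (the DG case), or its intersection with $H^1_0(\Om)$ (the $C^0$-IP case). With $h_F$ the length of an edge $F$ and $\jump\cdot$ the jump across it, set
\[
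\norm v_\cT^2\coloneqq\int_\Om\left[\abs{\nabla^2v}^2+\abs{\nabla v}^2+\abs v^2\right]+\sum_{F\text{ interior}}h_F^{-1}\norm{\jump{\nabla v}}_F^2+\sum_Fh_F^{-3}\norm{\jump v}_F^2.
\]
On boundary edges the jump is the trace. Let $u_\cT\in V_\cT$ be the solution of any one of the methods in~\cite[Section~5]{KS}, with fixed, sufficiently large penalty parameters. These include the methods of~\cite{SS14,NW}. The only property that we use is quasi-optimality~\cite[Theorem~4.3 and Section~5]{KS}: uniformly over all meshes,
\[
\norm{u-u_\cT}_\cT\lesssim\inf_{v\in V_\cT}\norm{u-v}_\cT.
\]
It implies that
\begin{equation}\label{eq:qo}
\norm{u-u_\cT}_\cT^2\lesssim\sum_{K\in\cT}\min_{P\in\bP_p}\norm{\nabla^2(u-P)}_K^2.
\end{equation}
In the DG case, choose the minimizer on each $K$ so that $u-P$ and its gradient have mean zero, and use the Poincar\'e and trace inequalities. In the $C^0$-IP case, apply nodal averaging to this function, as in the proof of~\cite[Corollary~4.4]{KS}.

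We also record that, under (D1),
\begin{equation}\label{eq:crude}
\min_{P\in\bP_2}\norm{\nabla^2(u-P)}_K\lesssim h_K(r_K+h_K)^{\gamma-1}\norm\Psi_K\qquad\forall K\in\bF.
\end{equation}
This follows from Poincar\'e's inequality if $r_K\geq h_K$, and by taking $P=0$ otherwise.

\section{Rates of convergence}\label{sec:rates}

\subsection{Summability of the local errors}

We first combine Theorem~\ref{thm:main} with the weighted estimate of Theorem~\ref{thm:H3}. The latter is enough near $\p\Om$, because the boundary is one-dimensional.

\begin{theorem}[Summability]\label{thm:sum}
Let $u$ solve~\eqref{eq:hjb} and assume \textup{(D2)}. Then $\sum_{K\in\bF}e(u,K)^\tau\lesssim1$ for every $\tau>2/3$.
\end{theorem}
\begin{proof}
It suffices to consider $\tau<1$ so close to $2/3$ that $q\coloneqq2\tau/(2-\tau)$ satisfies $(1-\gamma)q<1$.

\emph{Step 1.} Consider a family of sets $U\subset\Om$ with bounded overlap. Suppose that each $U$ has diameter $\lesssim t$, contains a disc of radius $\gtrsim t$, and satisfies $\dist(U,\p\Om)\lesssim t$ and $r_U\coloneqq\inf_Ur\gtrsim t$. At most $CR/t$ of these sets have $r_U\leq R$, so $\sum_Ur_U^{-(1-\gamma)q}\lesssim t^{-1}$. Since $\norm\Theta_U\leq r_U^{\gamma-1}\norm\Psi_U$, H\"older's inequality gives
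\begin{equation}\label{eq:layer}
\sum_U(t\norm\Theta_U)^\tau\leq t^\tau\Big(\sum_Ur_U^{-(1-\gamma)q}\Big)^{1-\tau/2}\Big(\sum_U\norm\Psi_U^2\Big)^{\tau/2}\lesssim t^{3\tau/2-1}.
\end{equation}
The exponent on the right is positive.

\emph{Step 2.} Cover $\Om$ by the maximal dyadic squares $W$ with $5B_W\subset\Om$, and assign each $K\in\bF$ to a square $W$ containing its barycentre. Suppose first that $\diam U_K\leq h_W$. Choose $Q\in\cD_k(W)$ containing the barycentre, with $h_Q/2<\diam U_K\leq h_Q$. Then $U_K\subset2B_Q$, so $e(u,K)\lesssim h_QE(u,2B_Q)$, and each $Q$ is chosen boundedly many times. By H\"older's inequality and~\eqref{eq:main}, these triangles contribute at most a constant times
\[
\sum_W\sum_{k\geq0}(2^{-k}h_W)^\tau4^{k(1-\tau)}\left(2^{\eps k}\norm\Theta_{4B_W}\right)^\tau\lesssim\sum_W\left(h_W\norm\Theta_{4B_W}\right)^\tau,
\]
provided that $\eps\tau<3\tau-2$. The last sum is bounded, by~\eqref{eq:layer} applied to the squares of each size.

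\emph{Step 3.} All other triangles satisfy $\dist(K,\p\Om)\lesssim h_K$. If $\inf_{U_K}r\geq h_K$, then Poincar\'e's inequality gives $e(u,K)\lesssim h_K\norm\Theta_{U_K}$, and we apply~\eqref{eq:layer} to each generation. Only boundedly many triangles remain in each generation, and they satisfy $e(u,K)\leq\norm{\nabla^2u}_{U_K}\lesssim h_K^\gamma$. Both contributions are summable over the generations.
\end{proof}

\subsection{An adaptive algorithm}

The following algorithm alternates thresholding and refinement, an idea that we take from the algorithms with coarsening in~\cite{BDD}. It does not require knowledge of any constant or exponent from the analysis.

Set $u_0\coloneqq0$. For $n=1,2,\dots$, let $t_n\coloneqq2^{-n}$. Let $\cM_n$ be the set of $K\in\bF$ of generation less than $n^2$ that satisfy at least one of
\begin{equation}\label{eq:mark}
\text{(i) }\ e(u_{n-1},K)>t_n^{3/2},\qquad\text{(ii) }\ h_K^2>t_nr_K,\qquad\text{(iii) }\ K\cap\p\Om\neq\emptyset\ \text{ and }\ h_K>t_nr_K.
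\end{equation}
Then carry out the following steps.
\begin{enumerate}
\item Starting from $\cT_0$, bisect the elements of the current mesh that belong to $\cM_n$, and restore conformity. Repeat until no element belongs to $\cM_n$, and call the result $\cT_n'$.
\item Obtain $\cT_n$ from $\cT_n'$ by $\lceil\log_2n\rceil$ uniform refinements.
\item Compute $u_n\coloneqq u_{\cT_n}$.
\end{enumerate}
Conditions~\eqref{eq:mark} are only evaluated on triangles that occur in the first step. The estimator of~\cite[Theorem~4.2]{KS} can be used as a stopping criterion.

\begin{theorem}[Convergence rate for HJB equations]\label{thm:rate}
Let $u$ solve~\eqref{eq:hjb}, assume \textup{(D2)}, and let $p\geq3$. For every $s<1$,
\begin{equation}\label{eq:rate}
\norm{u-u_n}_{\cT_n}\lesssim\left(\#\cT_1+\dots+\#\cT_n\right)^{-s}\qquad\forall n\geq1.
\end{equation}
\end{theorem}
\begin{proof}
Fix $\theta\in(0,\frac12)$ with $s<(1-\theta)/(1+2\theta)$, and set $\tau\coloneqq\frac23(1+2\theta)$. Write $d_n\coloneqq\norm{u-u_n}_{\cT_n}$ and $\delta_K\coloneqq\norm{\nabla^2(u-u_{n-1})}_{U_K}$. Then $\abs{e(u,K)-e(u_{n-1},K)}\leq\delta_K$, and the sum of $\delta_K^2$ over one mesh or one generation is $\lesssim d_{n-1}^2$.

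\emph{Step 1: the error.} For $K\in\cT_n'$, let $\omega_K^2$ be the contribution to~\eqref{eq:qo} of the elements of $\cT_n$ contained in $K$. If $K$ has generation at least $n^2$, then~\eqref{eq:crude} gives $\omega_K\lesssim h_K^\gamma\norm\Psi_K\lesssim t_n\norm\Psi_K$. Otherwise $K$ violates all three conditions in~\eqref{eq:mark}. If it meets $\p\Om$, then~\eqref{eq:crude} again gives $\omega_K\lesssim t_n\norm\Psi_K$.

For the remaining $K$, let $P$ attain $e(u,K)$. Cover $K$ by boundedly many discs $\frac12B$, where $B$ is centred in $K$ and has radius $c_0h_K/2$, so that $2B\subset U_K$. Lemmas~\ref{lem:inclass} and~\ref{lem:compact}, applied to $u-P$, give
\[
h_K\norm{\nabla^3(u-P)}_K\lesssim e(u,K)+h_K^2\norm\Theta_{U_K}.
\]
Here $h_K^2\leq t_nr_K$, and $r\geq r_K/2$ on $U_K$. The elements of $\cT_n$ in $K$ have size at most $h_K/n$, so Poincar\'e's inequality yields $\omega_K\lesssim n^{-1}e(u,K)+t_n\norm\Psi_{U_K}$. Since (i) fails,
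\[
e(u,K)\leq\min\{t_n^{3/2},e(u,K)\}+\delta_K.
\]
By Theorem~\ref{thm:sum}, the sum of the squares of these minima is $\lesssim t_n^{3(2-\tau)/2}=t_n^{2(1-\theta)}$. Altogether,
\[
d_n\leq Ct_n^{1-\theta}+Cn^{-1}d_{n-1}.
\]
As $C/n\leq\frac14$ for large $n$, induction gives $d_n\lesssim t_n^{1-\theta}$.

\emph{Step 2: the number of elements.} In a generation of size $h$, the number of triangles satisfying (ii) is $\lesssim\min\{h^{-2},1+h^2t_n^{-2}\}\lesssim t_n^{-1}$. The number satisfying (iii) is also $\lesssim t_n^{-1}$. A triangle satisfying (i) has $e(u,K)>t_n^{3/2}/2$ or $\delta_K>t_n^{3/2}/2$. By Theorem~\ref{thm:sum} and Step~1,
\[
\#\cM_n\lesssim n^2t_n^{-1}+t_n^{-3\tau/2}+n^2d_{n-1}^2t_n^{-3}\lesssim n^2t_n^{-1-2\theta}.
\]
The closure estimate gives $\#\cT_n\leq4n^2\#\cT_n'\lesssim n^4t_n^{-1-2\theta}$, and the same bound holds for $\#\cT_1+\dots+\#\cT_n$. Together with Step~1 and the choice of $\theta$, this proves~\eqref{eq:rate}.
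\end{proof}

\subsection{Sharpness and comparison with Isaacs equations}

\begin{theorem}[Sharp exponents]\label{thm:sharp}
Let $p\geq2$ and $N\geq\#\cT_0$.
\begin{enumerate}
\item[(a)] For~\eqref{eq:isaacs} under \textup{(D1)}, there is a mesh with $\#\cT\lesssim N$ and $\norm{u-u_\cT}_\cT\lesssim N^{-1/2}$.
\item[(b)] There is an HJB equation whose solution satisfies $\inf_{v\in V_\cT}\norm{u-v}_\cT\gtrsim N^{-1}$ on every mesh with $\#\cT\leq N$. There is an Isaacs equation with the lower bound $N^{-1/2}$. In both cases the operators are all equal to $\Delta$, and the source terms are polynomials of degree at most two with coefficients bounded independently of $N$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Let $t\coloneqq N^{-1/2}$, and bisect elements as long as $h_K>t(r_K+h_K)^{1-\gamma}$. In a generation of size $h$, at most $Ch^{-2}\min\{1,(h/t)^{2/(1-\gamma)}\}$ triangles satisfy this condition. The sum over all generations is $\lesssim t^{-2}$. The claim follows from the closure estimate, \eqref{eq:qo} and~\eqref{eq:crude}.

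(b) For $\omega\geq1$ and $j\in\{1,2\}$, let $g_j(x)\coloneqq\omega^{-j}\sin(\omega x_1)$. For $x\in\overline\Om$,
\[
g_2(x)=\min_{y\in\overline\Om}\left[g_2(y)+\nabla g_2(y)\cdot(x-y)+\tfrac12\abs{x-y}^2\right],\qquad
g_1(x)=\max_{y\in\overline\Om}\min_{\abs\xi\leq1}\left[g_1(y)+\xi\cdot(x-y)\right].
\]
So $\Delta u=g_2$ is an HJB equation and $\Delta u=g_1$ is an Isaacs equation of the stated form.

The elements of area at least $\abs\Om/(2N)$ cover at least half of $\Om$. Each of them contains an axis-parallel square of comparable area. Take $\omega=CN^{1/2}$, with $C$ so large that every horizontal section of such a square contains at least $2p$ full periods of $g_j$. On such a section, the polynomial $\Delta v$ changes sign at most $p-2$ times, so it keeps one sign on at least half of these periods. On one half of each such period, $\abs{g_j-\Delta v}\geq\abs{g_j}$. Hence $\sqrt2\norm{u-v}_\cT\geq\norm{g_j-\Delta v}_\Om\gtrsim\omega^{-j}$.
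\end{proof}

Thus no bound of the form~\eqref{eq:rate}, with a constant depending only on the data bounds, holds for $s>1$. For Isaacs equations, no such bound holds for $s>1/2$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first treat the classes $\cK$ with $\sigma=0$. Throughout this section, $\Pi$ denotes an affine subspace of the plane of symmetric matrices of trace one. For $j\in\{0,1,2\}$, consider the following statement.
\begin{quote}
(P$_j$) For each $\eps>0$ there is $C$ such that, for all $\Pi$ of dimension $j$, all squares $Q$, all $v\in\cK(B_Q,\cS\cap\Pi,0)$ and all $k\geq4$,
\[
\sum_{Q'\in\cD_k(Q)}E(v,2B_{Q'})\leq C2^{\eps k}E(v,B_Q).
\]
\end{quote}
Note that $2B_{Q'}\subset0.9B_Q$ for $k\geq4$. We shall prove (P$_j$) by induction on $j$, and deduce Theorem~\ref{thm:main} from (P$_2$).

\subsection{Counting the zeros of a derivative}

If a symmetric matrix $M$ satisfies $\abs{\Tr M}\leq\kappa\abs M$, then $-2\det M=\abs M^2-(\Tr M)^2\geq(1-\kappa^2)\abs M^2$. Since $\abs{\det M}\leq\abs{Me}\abs M$ for every unit vector $e$, we get
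\begin{equation}\label{eq:column}
\abs M^2\lesssim-\det M,\qquad\abs M\lesssim\abs{Me}.
\end{equation}
This is the quasiregularity that underlies the planar theory of~\cite{Ni}. We combine it with two classical devices: testing with truncations, and Lebesgue's oscillation estimate on circles.

\begin{lemma}\label{lem:zeros}
Let $z\in H^2_{\mathrm{loc}}(B_1)$ satisfy $\abs{\Delta z}\leq\kappa\abs{\nabla^2z}$. Let $w$ differ from $\p_1z$ by a constant, with $\abs w\leq1$ in $B_1$. Then $w$ is continuous, $\abs{\nabla^2z}\lesssim\abs{\nabla w}$ a.e., and
\begin{equation}\label{eq:wdecay}
\norm{\nabla w}_{B_\rho(y)}\lesssim(\rho/t)^{\gamma_0}\sup_{B_{2t}(y)}\abs w\qquad\text{if }\rho\leq t\text{ and }B_{2t}(y)\subset B_1.
\end{equation}
Moreover, consider $n$ discs $B$ whose closures each contain a zero of $w$, such that the discs $2B$ lie in $B_{0.9}$ and have bounded overlap. Then $\sum_B\sup_B\abs w\lesssim\log(2+n)$, with a constant that also depends on the overlap.
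\end{lemma}
\begin{proof}
Continuity follows from~\eqref{eq:decay} and Morrey's theorem. Let $M\coloneqq\nabla^2z$, so that $\nabla w=Me_1$ and $\abs M\lesssim\abs{\nabla w}$ by~\eqref{eq:column}. The field $V\coloneqq(-M_{22},M_{12})$ is divergence-free, and
\[
V\cdot\nabla w=-\det M\gtrsim\abs{\nabla w}^2,\qquad\abs V\lesssim\abs{\nabla w}.
\]
We test $\operatorname{div}V=0$ in three ways, with $\chi$ denoting suitable cut-off functions. Testing with $\chi^2w$ gives $\norm{\nabla w}_{B_t(y)}\lesssim\sup_{B_{2t}(y)}\abs w$, and then~\eqref{eq:decay} gives~\eqref{eq:wdecay}. Testing in a disc $B$ with $(\pm w-\max_{\p B}(\pm w))^+$ shows that $w$ attains its extreme values over $\overline B$ on $\p B$. Finally, let $w_t\coloneqq\max\{-t,\min\{w,t\}\}$ for $t>0$. Testing with $\chi^2w_t$ gives
\begin{equation}\label{eq:trunc}
\int_{B_{0.9}}\abs{\nabla w_t}^2\lesssim t\norm{\nabla w}_{B_{0.95}}\lesssim t.
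\end{equation}

Let $B$ be one of the discs, of radius $R$, and suppose that $\sup_B\abs w\geq t$. By the maximum principle, $w_t$ has oscillation at least $t$ on every concentric circle of radius $\rho\in(R,2R)$. For almost every such $\rho$, the integral of $\abs{\nabla w_t}^2$ over this circle is then at least $t^2/(\pi\rho)$. Hence $\int_{2B}\abs{\nabla w_t}^2\geq t^2\log2/\pi$. By~\eqref{eq:trunc}, there are at most $C/t$ such discs. The $i$-th largest of the numbers $\sup_B\abs w$ is therefore at most $C/i$, and summation completes the proof.
\end{proof}

\subsection{The limit problem}

In this subsection, $Q$ is the unit square centred at the origin, so that $B_Q=B_1$. We call $a_0,\dots,a_j\in\cS$ \emph{$\delta$-independent} if each $a_i$ with $i\geq1$ has distance at least $\delta$ from the affine hull of $a_0,\dots,a_{i-1}$.

\begin{lemma}\label{lem:limit}
Let $a_0,\dots,a_j\in\cS$ be $\delta$-independent, with affine hull $\Pi$. Let $v\in C^2(B_1)\cap H^3_{\mathrm{loc}}(B_1)$ satisfy $\abs{\nabla^2v}\leq1$. Let $H_*\colon\R^2\to\R^{2\times2}_{\mathrm{sym}}$ be linear, and set $\eta\coloneqq\nabla^2v-H_*$. Suppose that
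\begin{enumerate}
\item[(i)] each $x\in B_1$ maximizes $a:\eta$ over $B_1$ for some $a\in\cS\cap\Pi$;
\item[(ii)] $\osc_{B_1}(a_i:\eta)\leq6$ for $i=0,\dots,j$.
\end{enumerate}
Let $k\geq7$. Let $\cG$ be the set of $Q'\in\cD_k(Q)$ such that each of the functions $a_i:\eta$ attains its maximum over $B_1$ at some point of $\overline{B_{Q'}}$. Then
\[
\sum_{Q'\in\cG}E(v,2B_{Q'})\leq C(\delta)\,k.
\]
\end{lemma}
\begin{proof}
If $j=0$, then $a_0:\eta$ is constant by (i), so $a_0:\nabla^2v$ is affine. The entries of $\nabla^2v$ are thus bounded solutions of a homogeneous elliptic equation with constant coefficients. It follows that $\abs{\nabla^4v}\lesssim1$ in $B_{0.9}$, and each term in the sum is $\lesssim4^{-k}$. We may now assume that $j\geq1$ and $\cG\neq\emptyset$.

\emph{Step 1: normalization.} The hypotheses and the set $\cG$ depend on $H_*$ only through the functions $a_i:H_*$. If $j=1$, we may therefore assume that $H_*$ is the Hessian of a homogeneous cubic. To see this, note that $P\mapsto(a_0:\nabla^2P,a_1:\nabla^2P)$ maps homogeneous cubics to pairs of linear functions, and that both spaces have dimension four. A linear change of variables makes $a_0$ and $a_1$ diagonal, and they are not proportional. Any $P$ in the kernel then has $\p_{11}P=\p_{22}P=0$, so $P=0$. The map is therefore bijective.

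For $j=1$ or $2$, the curl of the vector field $H_*e$ is a constant that depends linearly on $e\in\R^2$. It thus vanishes for some unit vector. Since the rest of the argument involves only discs, we may rotate coordinates so that this vector is $e_1$. Then $\eta e_1$ is curl-free.

By (i), for any $x,y\in B_1$ there are $a_x,a_y\in\cS$ with $a_x:(\eta(y)-\eta(x))\leq0\leq a_y:(\eta(y)-\eta(x))$. Some convex combination of them annihilates $\eta(y)-\eta(x)$. Using~\eqref{eq:kappa} and passing to the limit in difference quotients, we obtain for every $\xi\in\R^2$
\begin{equation}\label{eq:etacordes}
\abs{\Tr\p_\xi\eta}\leq\kappa\abs{\p_\xi\eta}\qquad\text{a.e.\ in }B_1.
\end{equation}

\emph{Step 2: switching functions.} Let $\hat a_i\coloneqq a_i/(a_i)_{22}$. Since $\hat a_i-\hat a_0$ has zero $(2,2)$-entry, there are vectors $\xi_i$ with $(\hat a_i-\hat a_0):M=\xi_i\cdot Me_1$ for all symmetric $M$. The matrices $a_i$ have trace one and are $\delta$-independent, and $m\leq(a_i)_{22}\leq1$. Hence $c(\delta)\leq\abs{\xi_i}\lesssim1$ for $i\geq1$, and $\abs{\det(\xi_1,\xi_2)}\geq c(\delta)$ if $j=2$, for some $c(\delta)>0$. Define
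\[
\psi_i\coloneqq\max_{B_1}(\hat a_i:\eta)-\hat a_i:\eta,\qquad w_i\coloneqq\psi_0-\psi_i=\xi_i\cdot\eta e_1+\text{const}.
\]
We have $0\leq\psi_i\leq6/m$ by (ii). If $Q'\in\cG$, then both $\psi_0$ and $\psi_i$ vanish somewhere in $\overline{B_{Q'}}$. So $w_i$ has a zero there, by the intermediate value theorem.

For $1\leq i\leq j$, let $z_i(x)\coloneqq\p_{\xi_i}v(x)-\frac12x\cdot H_*(\xi_i)x$. Then $\nabla^2z_i=\p_{\xi_i}\eta$. Because $\eta e_1$ is curl-free,
\[
\nabla w_i=\p_{\xi_i}(\eta e_1)=\nabla\p_1z_i.
\]
By~\eqref{eq:etacordes}, Lemma~\ref{lem:zeros} applies to $z_i$ and $w_i$, after multiplication by $m/6$. As $k\geq7$, the discs $16B_{Q'}$ lie in $B_{0.9}$. Therefore
\begin{equation}\label{eq:wsum}
\abs{\p_{\xi_i}\eta}\lesssim\abs{\nabla w_i},\qquad\sum_{Q'\in\cG}\sup_{8B_{Q'}}\abs{w_i}\lesssim k.
\end{equation}

\emph{Step 3: control of the Hessian.} We claim that $\abs{\nabla\eta}\leq C(\delta)\sum_{i=1}^j\abs{\nabla w_i}$. For $j=2$ this follows from~\eqref{eq:wsum} and the bound on $\det(\xi_1,\xi_2)$. For $j=1$, let $e\coloneqq\xi_1/\abs{\xi_1}$, and let $e'$ be a unit vector orthogonal to $e$. The tensor $\nabla\eta$ is fully symmetric by Step~1. So~\eqref{eq:etacordes} and~\eqref{eq:column} give $\abs{\p_{e'}\eta}\lesssim\abs{(\p_{e'}\eta)e}=\abs{(\p_e\eta)e'}\leq\abs{\p_e\eta}$, and the claim follows again.

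Let $P$ be a cubic whose third derivative is the symmetrization of the constant tensor $\nabla H_*$. Symmetrization is an orthogonal projection that fixes $\nabla^3v$, so $\abs{\nabla^3(v-P)}\leq\abs{\nabla\eta}$. The claim, \eqref{eq:wdecay} and Morrey's theorem now give
\[
E(v,2B_{Q'})\leq\osc_{2B_{Q'}}\nabla^2(v-P)\leq C(\delta)\sum_{i=1}^j\sup_{8B_{Q'}}\abs{w_i}.
\]
Summing over $\cG$ and using~\eqref{eq:wsum} completes the proof.
\end{proof}

\subsection{Two compactness arguments}

The first argument shows that (P$_j$) is stable under perturbation.

\begin{lemma}\label{lem:perturb}
Assume \textup{(P$_j$)} and let $\eps>0$. There are $k\geq4$ and $\delta>0$ with the following property. If $\cZ\subset\cS$ lies within distance $\delta$ of some $\Pi$ of dimension $j$, and $v\in\cK(B_Q,\cZ,\sigma)$, then
\[
\sum_{Q'\in\cD_k(Q)}E(v,2B_{Q'})\leq2^{\eps k}E(v,B_Q)+4^k\delta^{-1}h_Q\sigma.
\]
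\end{lemma}
\begin{proof}
Let $C$ be the constant in (P$_j$) for the exponent $\eps/2$, and fix $k\geq4$ with $C<2^{\eps k/2}$. Suppose that there is a counterexample $v_n$ for each $\delta=1/n$. The left-hand side never exceeds $4^kE(v,B_Q)$, so $h_Q\sigma_n<E(v_n,B_Q)/n$. After rescaling and subtracting cubics, we may assume that $B_Q=B_1$, that $\norm{\nabla^2v_n}_{L^\infty(B_1)}=E(v_n,B_1)=1$, and that $\sigma_n\to0$.

By Lemma~\ref{lem:compact}, after subtracting affine functions, a subsequence converges in $C^2_{\mathrm{loc}}(B_1)$ to some $v$. We may also assume that the subspaces converge to some $\Pi$. For each fixed $x$, the vectors $g$ in~\eqref{eq:class} are bounded, so $v\in\cK(B_1,\cS\cap\Pi,0)$. Moreover $E(v,B_1)\leq1$ and $\sum_{Q'}E(v,2B_{Q'})\geq2^{\eps k}$. This contradicts (P$_j$).
\end{proof}

For the second argument, let $\Pi$ have dimension $j$ and let $v\in\cK(B,\cS\cap\Pi,0)$ for some disc $B$. A \emph{contact triple} $(x,a,\ell)$ consists of a point $x\in B$, a matrix $a\in\cS\cap\Pi$ and an affine function $\ell$ such that
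\[
a:\nabla^2v\leq\ell\ \text{ in }B,\qquad a:\nabla^2v(x)=\ell(x).
\]
Every $x\in B$ occurs in a contact triple. For a square $Q$ with $2B_Q\subset B$, set $E_Q\coloneqq E(v,2B_Q)$ and
\[
\cZ_Q\coloneqq\operatorname{conv}\{a:\ (x,a,\ell)\text{ is a contact triple with }x\in\overline{B_Q}\}.
\]
Both $E_Q$ and $\cZ_Q$ decrease on passing to dyadic subsquares, and $v\in\cK(B_Q,\cZ_Q,0)$. Let $\abs{\cZ_Q}$ denote the $j$-dimensional measure, which equals one if $j=0$. We call $Q$ \emph{$\delta$-thin} if $j\geq1$ and $\cZ_Q$ lies within distance $\delta$ of some $\Pi'$ of dimension $j-1$.

Let $\Gamma_a$ be the concave envelope of $a:\nabla^2v$ in $B$, that is, the infimum of its affine majorants. Then $-\Delta\Gamma_a$ is a nonnegative measure. For each $n$, fix a $1/n$-net $\cN_n$ of $\cS\cap\Pi$ with at most $Cn^2$ points, and set
\[
\mu_n\coloneqq\sum_{a\in\cN_n}(-\Delta\Gamma_a).
\]
Subtracting a cubic from $v$ changes each $\Gamma_a$ by an affine function, so it does not affect $\cZ_Q$ or $\mu_n$. Since we are in the plane, $\mu_n(\theta B_Q)$ and $E_Q$ transform in the same way under the rescalings of $v$.

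\begin{lemma}\label{lem:fat}
For each $\delta>0$ there is $C_\delta\geq1$ such that, for every $k\geq7$, there is an integer $n\geq3$, independent of $B$, $\Pi$ and $v$, with the following property. If $Q$ is not $\delta$-thin, $nB_Q\subset B$ and $\mu_n(nB_Q)\leq E_Q/n$, then
\begin{equation}\label{eq:fat}
\sum_{\substack{Q'\in\cD_k(Q)\\ \abs{\cZ_{Q'}}>\abs{\cZ_Q}-1/n}}E_{Q'}\leq C_\delta\,k\,E_Q.
\end{equation}
\end{lemma}
\begin{proof}
Take $C_\delta\coloneqq C(\delta/2)+1$, with the constant of Lemma~\ref{lem:limit}. Fix $k$, and suppose that there is a counterexample $v_n$, with subspace $\Pi_n$, for every $n$.

\emph{Step 1: passage to the limit.} After rescaling and subtracting cubics, $Q$ is the unit square centred at the origin and $\norm{\nabla^2v_n}_{L^\infty(B_2)}=E_Q=1$. The domain of $v_n$ contains $B_n$, and $\mu_n(B_n)\leq1/n$. Let $\cC_n$ be the set of contact triples of $v_n$ with $x\in\overline{B_1}$. For each of them, $\ell\geq-1$ on $B_2$ and $\ell(x)\leq1$, so $\abs{\nabla\ell}\leq2$. The sets $\cC_n$ are thus compact and uniformly bounded.

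By Lemma~\ref{lem:compact}, after subtracting affine functions and passing to a subsequence, $v_n\to v$ in $C^2_{\mathrm{loc}}(B_2)$ with $v\in H^3_{\mathrm{loc}}(B_2)$. We may also assume that $\Pi_n\to\Pi$, and that the squares $Q'$ in the sum~\eqref{eq:fat} form a set $\cG_0$ independent of $n$. Hence
\begin{equation}\label{eq:contra}
\sum_{Q'\in\cG_0}E(v,2B_{Q'})\geq C_\delta k.
\end{equation}
Finally, we may assume that $\cC_n\to\cC$ in the Hausdorff metric, and that for each $Q'\in\cG_0$ the subsets of $\cC_n$ with $x\in\overline{B_{Q'}}$ converge to some $\cC_{Q'}\subset\cC$. Every $x\in\overline{B_1}$ occurs in a triple of $\cC$. For $(x,a,\ell)\in\cC$, we have $a:\nabla^2v\leq\ell$ in $B_2$, with equality at $x$.

Let $\cZ\subset\cS\cap\Pi$ be the convex hull of the matrices occurring in $\cC$. It is the limit of the sets $\cZ_Q$ of $v_n$. If $j\geq1$, it does not lie within distance $\delta/2$ of any $\Pi'$ of dimension $j-1$. Choose an extreme point $a_0$ of $\cZ$, and then successively extreme points $a_1,\dots,a_j$ that maximize the distance from the affine hull of the previous ones. These matrices are $\delta/2$-independent, and their affine hull is $\Pi$.

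For $Q'\in\cG_0$, the convex hull of the matrices occurring in $\cC_{Q'}$ is a compact convex subset of $\cZ$ of the same $j$-dimensional measure. It therefore equals $\cZ$. The extreme points of the convex hull of a compact set belong to that set, so
\begin{equation}\label{eq:allactive}
\text{each of }a_0,\dots,a_j\text{ occurs in a triple of }\cC_{Q'}\qquad\forall Q'\in\cG_0.
\end{equation}

\emph{Step 2: the slope is an affine function of the matrix.} Take finitely many triples $(x_i,b_i,\ell_i)\in\cC$ such that the $b_i$ have affine hull $\Pi$. Let $(\theta_i)$ and $(\theta_i')$ be positive weights, each with sum one, such that $\sum_i\theta_ib_i=\sum_i\theta_i'b_i\eqqcolon b$. We claim that
\[
\ell\coloneqq\sum_i\theta_i\ell_i\qquad\text{and}\qquad\ell'\coloneqq\sum_i\theta_i'\ell_i
\]
have the same gradient.

Choose $(x_i^n,b_i^n,\ell_i^n)\in\cC_n$ converging to $(x_i,b_i,\ell_i)$, and $b^n\in\cN_n$ converging to $b$. For large $n$, the $b_i^n$ have affine hull $\Pi_n$. So $b^n$ can be written as a convex combination of them in two ways, with weights tending to $(\theta_i)$ and $(\theta_i')$, respectively. The corresponding combinations of the $\ell_i^n$ majorize $b^n:\nabla^2v_n$. Therefore they majorize its concave envelope $\Gamma^n$ on $B_n$. We also have $\Gamma^n\geq-1$ on $B_1$.

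For $R>1$, let $\varphi_R\in C^{1,1}(\R^2)$ be the radial function supported in $\overline{B_R}$ with $-\Delta\varphi_R=\mathbf 1_{B_1}/\abs{B_1}-\mathbf 1_{B_R}/\abs{B_R}$. Since $b^n\in\cN_n$, we have for $n>R$
\[
\frac1{\abs{B_1}}\int_{B_1}\Gamma^n-\frac1{\abs{B_R}}\int_{B_R}\Gamma^n=\int\varphi_R\,d(-\Delta\Gamma^n)\leq\frac{\norm{\varphi_R}_{L^\infty}}n.
\]
Letting $n\to\infty$ shows that the mean of $\min\{\ell,\ell'\}=\frac12(\ell+\ell')-\frac12\abs{\ell-\ell'}$ over $B_R$ is at least $-1$, for every $R>1$. If $\nabla\ell\neq\nabla\ell'$, this mean tends to $-\infty$ as $R\to\infty$. The claim follows.

Any vector $(\zeta_i)$ with $\sum_i\zeta_i=0$ and $\sum_i\zeta_ib_i=0$ is a multiple of a difference of two such weights, and hence satisfies $\sum_i\zeta_i\nabla\ell_i=0$. Apply this to $j+1$ fixed triples with matrices $a_0,\dots,a_j$ together with an arbitrary further triple. We obtain an affine map $G\colon\Pi\to\R^2$ such that $\nabla\ell=G(a)$ for all $(x,a,\ell)\in\cC$. As the matrices in $\Pi$ have trace one, $G$ extends to a linear map. So there is a linear $H_*\colon\R^2\to\R^{2\times2}_{\mathrm{sym}}$ with $G(a)\cdot y=a:H_*(y)$ for all $a\in\Pi$ and $y\in\R^2$.

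\emph{Step 3: conclusion.} Let $\eta\coloneqq\nabla^2v-H_*$. For $(x,a,\ell)\in\cC$, the function $a:\eta$ differs from $a:\nabla^2v-\ell$ by a constant. It therefore attains its maximum over $B_2$ at $x$, and its oscillation over $B_1$ is at most $2+4=6$. Thus the hypotheses of Lemma~\ref{lem:limit} hold with $\delta/2$ in place of $\delta$, and $\cG_0\subset\cG$ by~\eqref{eq:allactive}. Its conclusion contradicts~\eqref{eq:contra}.
\end{proof}

\subsection{Induction on the dimension and proof of Theorem~\ref{thm:main}}

\begin{theorem}\label{thm:Pj}
The statements \textup{(P$_0$)}, \textup{(P$_1$)} and \textup{(P$_2$)} hold.
\end{theorem}
\begin{proof}
Let $j\in\{0,1,2\}$, and assume (P$_{j-1}$) if $j\geq1$. Fix $\eps>0$. We choose the parameters in the following order.
\begin{itemize}
\item If $j\geq1$, let $k_0$ and $\delta$ be given by Lemma~\ref{lem:perturb} for dimension $j-1$. If $j=0$, set $k_0=\delta=1$.
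\item Let $k\geq7$ be a multiple of $k_0$ with $C_\delta k\leq2^{\eps k}$.
\item Let $n$ be given by Lemma~\ref{lem:fat} for these $\delta$ and $k$.
\end{itemize}
Below, $C$ may depend on these parameters, but not on $v$ or $\Pi$.

Let $v\in\cK(B_{Q_0},\cS\cap\Pi,0)$. We may assume that $B_{Q_0}=B_1$ and $\norm{\nabla^2v}_{L^\infty(B_1)}=E(v,B_1)=1$, and we use the notation of Lemma~\ref{lem:fat} with $B=B_1$. Then $\abs{\Gamma_a}\leq1$, and testing $-\Delta\Gamma_a\geq0$ with a cut-off function gives $\mu_n(B_{0.9})\leq C$. There is $i_0\geq4$, depending only on $n$, such that $nB_Q\subset B_{0.9}$ for all $Q\in\cD_i(Q_0)$ with $i\geq i_0$. For these squares, define the weight
\[
\Lambda_Q\coloneqq4^{kn\abs{\cZ_Q}}.
\]
It satisfies $1\leq\Lambda_Q\leq C$ and does not increase on passing to subsquares. We claim that
\begin{equation}\label{eq:step}
\sum_{Q'\in\cD_k(Q)}\Lambda_{Q'}E_{Q'}\leq(2^{\eps k}+1)\Lambda_QE_Q+C\mu_n(nB_Q).
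\end{equation}
There are three cases.

If $Q$ is $\delta$-thin, then so are all its dyadic subsquares. Applying Lemma~\ref{lem:perturb} with $\sigma=0$ a total of $k/k_0$ times gives $\sum_{Q'}E_{Q'}\leq2^{\eps k}E_Q$, and~\eqref{eq:step} follows.

If $\mu_n(nB_Q)>E_Q/n$, then the left-hand side of~\eqref{eq:step} is at most $4^k\Lambda_QE_Q\leq C\mu_n(nB_Q)$.

Otherwise Lemma~\ref{lem:fat} applies. The squares in~\eqref{eq:fat} contribute at most $2^{\eps k}\Lambda_QE_Q$. Every other square has $\Lambda_{Q'}\leq4^{-k}\Lambda_Q$, so together these contribute at most $\Lambda_QE_Q$. This proves~\eqref{eq:step}.

Let $S_i\coloneqq\sum_{Q\in\cD_i(Q_0)}\Lambda_QE_Q$. The discs $nB_Q$ of one level have overlap at most $Cn^2$, and $2^{\eps k}+1\leq2^{2\eps k}$. Summing~\eqref{eq:step} therefore gives $S_{i+k}\leq2^{2\eps k}S_i+C$ for $i\geq i_0$. Since $E_Q\leq1$, the sums at levels $4\leq i<i_0+k$ are bounded by $C$. We conclude that $\sum_{Q\in\cD_i(Q_0)}E_Q\leq C2^{2\eps i}$ for all $i\geq4$. As $\eps$ is arbitrary, this is (P$_j$).
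\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k$ and $\delta$ be given by Lemma~\ref{lem:perturb} for $j=2$, in which case we may take $\cZ=\cS$. Set $S_i\coloneqq\sum_{Q\in\cD_i(W)}E(u,2B_Q)$. By Lemma~\ref{lem:inclass}, $u\in\cK(B_Q,\cS,\sigma_Q)$ with $\sigma_Q\lesssim\norm\Theta_{2B_Q}$. The discs $2B_Q$ of one level have bounded overlap and lie in $2B_W$. Hence the Cauchy--Schwarz inequality gives
\[
\sum_{Q\in\cD_i(W)}h_Q\sigma_Q\lesssim h_W\norm\Theta_{2B_W}\lesssim\norm\Theta_{4B_W}.
\]
Lemma~\ref{lem:perturb} now yields $S_{i+k}\leq2^{\eps k}S_i+C\norm\Theta_{4B_W}$ for all $i\geq0$. Furthermore, $S_0\lesssim\norm\Theta_{4B_W}$ by~\eqref{eq:osc}, and $S_{i+1}\leq4S_i$. Iteration gives $S_i\lesssim2^{\eps i}\norm\Theta_{4B_W}$ for all $i\geq0$, which is~\eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BS} G.~Barles, P.~E.~Souganidis: Convergence of approximation schemes for fully nonlinear second order equations. Asymptotic Anal. 4, 271--283 (1991).
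\bibitem{BDD} P.~Binev, W.~Dahmen, R.~DeVore: Adaptive finite element methods with convergence rates. Numer. Math. 97, 219--268 (2004).
\bibitem{BDDP} P.~Binev, W.~Dahmen, R.~DeVore, P.~Petrushev: Approximation classes for adaptive methods. Serdica Math. J. 28, 391--416 (2002).
\bibitem{BCDN} G.~Bonnet, A.~Cangiani, A.~Dedner, R.~H.~Nochetto: Virtual element methods for a class of fully nonlinear elliptic PDEs. arXiv:2607.03850 (2026).
\bibitem{BK} S.~C.~Brenner, E.~L.~Kawecki: Adaptive $C^0$ interior penalty methods for Hamilton--Jacobi--Bellman equations with Cordes coefficients. J. Comput. Appl. Math. 388, 113241 (2021).
\bibitem{BE} H.~Brezis, L.~C.~Evans: A variational inequality approach to the Bellman--Dirichlet equation for two elliptic operators. Arch. Rational Mech. Anal. 71, 1--13 (1979).
\bibitem{CDS} L.~Caffarelli, D.~De Silva, O.~Savin: Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D. Arch. Ration. Mech. Anal. 228, 477--493 (2018).
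\bibitem{CN} J.~Cheeger, A.~Naber: Lower bounds on Ricci curvature and quantitative behavior of singular sets. Invent. Math. 191, 321--339 (2013).
\bibitem{DD} S.~Dahlke, R.~A.~DeVore: Besov regularity for elliptic boundary value problems. Comm. Partial Differential Equations 22, 1--16 (1997).
\bibitem{Ev} L.~C.~Evans: Classical solutions of fully nonlinear, convex, second-order elliptic equations. Comm. Pure Appl. Math. 35, 333--363 (1982).
\bibitem{FR} X.~Fern\'andez-Real: Bellman equations with sub-Lipschitz Hessians. arXiv:2607.11618 (2026).
\bibitem{FRRO} X.~Fern\'andez-Real, X.~Ros-Oton: Regularity Theory for Elliptic PDE. EMS Press (2022).
\bibitem{FS} W.~H.~Fleming, H.~M.~Soner: Controlled Markov Processes and Viscosity Solutions, 2nd edn. Springer (2006).
\bibitem{GS} D.~Gallistl, E.~S\"uli: Mixed finite element approximation of the Hamilton--Jacobi--Bellman equation with Cordes coefficients. SIAM J. Numer. Anal. 57, 592--614 (2019).
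\bibitem{GM} F.~D.~Gaspoz, P.~Morin: Approximation classes for adaptive higher order finite element approximation. Math. Comp. 83, 2127--2160 (2014).
\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger: Elliptic Partial Differential Equations of Second Order. Springer (2001).
\bibitem{KS} E.~L.~Kawecki, I.~Smears: Unified analysis of discontinuous Galerkin and $C^0$-interior penalty finite element methods for Hamilton--Jacobi--Bellman and Isaacs equations. ESAIM Math. Model. Numer. Anal. 55, 449--478 (2021). Numbering as in arXiv:2006.07202.
\bibitem{KS2} E.~L.~Kawecki, I.~Smears: Convergence of adaptive discontinuous Galerkin and $C^0$-interior penalty finite element methods for Hamilton--Jacobi--Bellman and Isaacs equations. Found. Comput. Math. 22, 315--364 (2022).
\bibitem{Kr1} N.~V.~Krylov: Boundedly inhomogeneous elliptic and parabolic equations. Izv. Akad. Nauk SSSR Ser. Mat. 46, 487--523 (1982).
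\bibitem{Kr2} N.~V.~Krylov: Rate of convergence of difference approximations for uniformly nondegenerate elliptic Bellman's equations. arXiv:1203.2905 (2012).
\bibitem{MPS} A.~Maugeri, D.~K.~Palagachev, L.~G.~Softova: Elliptic and Parabolic Equations with Discontinuous Coefficients. Wiley-VCH (2000).
\bibitem{MW} T.~S.~Motzkin, W.~Wasow: On the approximation of linear elliptic differential equations by difference equations with positive coefficients. J. Math. Physics 31, 253--259 (1953).
\bibitem{NW} M.~Neilan, M.~Wu: Discrete Miranda--Talenti estimates and applications to linear and nonlinear PDEs. J. Comput. Appl. Math. 356, 358--376 (2019).
\bibitem{Ni} L.~Nirenberg: On nonlinear elliptic partial differential equations and H\"older continuity. Comm. Pure Appl. Math. 6, 103--156 (1953).
\bibitem{SS13} I.~Smears, E.~S\"uli: Discontinuous Galerkin finite element approximation of nondivergence form elliptic equations with Cord\`es coefficients. SIAM J. Numer. Anal. 51, 2088--2106 (2013).
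\bibitem{SS14} I.~Smears, E.~S\"uli: Discontinuous Galerkin finite element approximation of Hamilton--Jacobi--Bellman equations with Cordes coefficients. SIAM J. Numer. Anal. 52, 993--1016 (2014).
\bibitem{St} R.~Stevenson: The completion of locally refined simplicial partitions created by bisection. Math. Comp. 77, 227--241 (2008).
\bibitem{Wi} K.-O.~Widman: H\"older continuity of solutions of elliptic systems. Manuscripta Math. 5, 299--308 (1971).
\end{thebibliography}

\end{document}
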